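\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[mathscr]{euscript}
\usepackage[margin=28mm]{geometry}

\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\TG}{\mathbf{Gr}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cI}{\mathscr{I}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cB}{\mathscr{B}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\cZ}{\mathscr{Z}}
\newcommand{\hT}{\widehat{T}}
\newcommand{\Wgr}{W_{\mathrm{af}}^0}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\bj}{\mathbf{j}}

\newtheorem*{thmA}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
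\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\title{Equivariant quantum $K$-theory of affine Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct the torus-equivariant quantum $K$-ring of the affine Grassmannian of a simple algebraic group and prove that its Schubert structure constants are positive. The moduli spaces of rational curves are not compact, and the constants have poles in the loop rotation parameter $q$. We show that a constant of degree $d$, multiplied by $(1-q)\cdots(1-q^d)$ and by the classical sign, is a polynomial with nonnegative integer coefficients in the classes $e^{\alpha_i}-1$ of the affine simple roots. We also determine the ring in the limit $q\to1$: its product is dual to the classical coproduct multiplied by one explicit exponential in the Pontryagin ring. In types B and D this is a symmetric-function identity for all the limiting structure constants.
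\end{abstract}

\maketitle

\section{Introduction}

This paper develops quantum $K$-theoretic Schubert calculus on the affine Grassmannian $\Gr_G$ of a simple algebraic group $G$. We construct the quantum $K$-ring, prove positivity of its structure constants, and relate it to the Pontryagin product. The results hold in every Lie type.

Peterson's ``quantum equals affine'' principle, proved in $K$-theory by Kato \cite{Ka}, identifies localizations of the Pontryagin ring $K^T_*(\Gr_G)$ and of the quantum $K$-ring of $G/B$. Brahma, Ikeda and Shimozono \cite{BIS} recently realized $K^T_*(\Gr_G)$ by symmetric functions in the last classical types, B and D, with positivity and quantum $K$-theory among their goals. We shall see that the Pontryagin ring also governs the quantum $K$-theory of $\Gr_G$ itself.

For finite-dimensional flag varieties, positivity is due to Brion \cite{Bri} in $K$-theory and to Anderson, Griffeth and Miller \cite{AGM} in equivariant $K$-theory. Its quantum version has just been proved by Buch, Chaput, Mihalcea and Perrin \cite{BCMP}; see also \cite{QB} for $G/B$. For Kac--Moody flag varieties, positivity of the classical product is due to Kumar \cite{Ku} and Baldwin and Kumar \cite{BK}. On the quantum side, Guest and Otofuji \cite{GO} and Mare and Mihalcea \cite{MM} studied multiplication by divisors on affine flag manifolds. Braverman \cite{Bra} and Braverman and Finkelberg \cite{BF} studied their $J$-functions. We know of no earlier positivity theorem for the full quantum $K$-ring of an infinite-dimensional flag variety.

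The affine case has a difficulty of its own. Based rational curves in the loop group are instantons \cite{At,BFG}, and they do not have proper moduli, even after stable maps are admitted. The Gromov--Witten invariants are therefore rational functions, and the usual formulation of positivity does not apply to them. We use the polynomial whose roots are the jumping lines of the instanton. It gives a proper flat map from the moduli space to an affine space. This map determines the denominators, and its Koszul complex has exactly the sign required by the Kawamata--Viehweg vanishing theorem.

The rest of the positivity argument follows \cite{Bri,AGM,Ku,BK}. The role of nef and big boundary divisors in the quantum setting was pointed out by Li and Mihalcea \cite[Remark 6.7]{LM}. We claim no novelty for this strategy.

\subsection{The thick affine Grassmannian}
Let $G$ be a complex simple, simply connected group of rank $r$, with highest root $\theta$ and dual Coxeter number $h^\vee$. Put
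\[
\Gr=\Gr_G=G[z^{\pm1}]/G[z]\ \subset\ \TG=G(\!(z^{-1})\!)/G[z].
\]
The thick Grassmannian $\TG$ is a separated scheme of infinite type. A point $x\in\TG$ is a $G$-bundle $\cE_x$ on $\PP^1$, trivialized on the formal disc at $\infty$. We denote the base point by $o$.

Let $T$ be a maximal torus of the adjoint group, and let $\hT=T\times\C^\times$, where $c\in\C^\times$ acts on loops by $g(z)\mapsto g(cz)$. The affine simple roots $\alpha_0,\dots,\alpha_r$ form a basis of the character lattice of $\hT$, and $\delta=\alpha_0+\theta$ is the projection to $\C^\times$. To match the formulas of \cite{BIS}, we write $e^\lambda$ for the class of the \emph{dual} of the representation of weight $\lambda$. Set
\[
R=R(\hT),\qquad q=e^\delta,\qquad (q;q)_d=\prod_{k=1}^d(1-q^k),\qquad R'=R\bigl[(1-q^k)^{-1}:k\ge1\bigr].
\]

\subsection{Schubert bases}
Let $I^+\subset G[z]$ and $I^-\subset G[\![z^{-1}]\!]$ be the opposite Iwahori subgroups, and let $\Wgr$ be the set of affine Grassmannian elements of the affine Weyl group. For $w\in\Wgr$, the Schubert variety $X_w=\overline{I^+wo}\subset\Gr$ has dimension $\ell(w)$, and $X^w=\overline{I^-wo}\subset\TG$ has codimension $\ell(w)$.

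The classes $\cI_w$ of the ideal sheaves of the boundaries $\partial X_w\subset X_w$ form an $R$-basis of $K_*=K^{\hT}_*(\Gr)$. The classes $\cO^w=[\cO_{X^w}]$ are dual to them under the Euler characteristic pairing \cite{KS,LSS,BK}:
\[
K^*=K_{\hT}(\TG)=\prod_{w\in\Wgr}R\,\cO^w=\operatorname{Hom}_R(K_*,R),
\qquad \langle\cO^u,\cI_w\rangle=\delta_{uw}.
\]

\subsection{Positivity of the quantum product}
In \S\ref{S:ring} we apply the definition of Givental and Lee \cite{Gi2,Lee} to genus zero stable maps to $\TG$. This gives a product on $(R'\otimes_RK^*)[\![Q]\!]$, which we write as
\[
\cO^u\star\cO^v=\sum_{w\in\Wgr}\sum_{d\ge0}N_{u,v}^{w,d}\,Q^d\,\cO^w,\qquad N_{u,v}^{w,d}\in R'.
\]

\begin{thmA}[Theorems \ref{T:ring} and \ref{T:pos}]
The product $\star$ is commutative and associative, with unit $1$. For all $u,v,w\in\Wgr$ and $d\ge0$,
\begin{equation}\label{E:main}
(-1)^{\ell(u)+\ell(v)+\ell(w)}\,(q;q)_d\,N_{u,v}^{w,d}\ \in\ \Z_{\ge0}[e^{\alpha_0}-1,\dots,e^{\alpha_r}-1].
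\end{equation}
\end{thmA}

The case $d=0$ is the theorem of Baldwin and Kumar for $\Gr$.

\subsection{Relation to the Pontryagin product}
By \eqref{E:main} we may substitute $Q=(q-1)\sQ$ and then put $q=1$. The result is a $T$-equivariant quantum $K$-ring with structure constants
\[
\bar N_{u,v}^{w,d}=\lim_{q\to1}(q-1)^dN_{u,v}^{w,d}\in\tfrac1{d!}R(T).
\]
It has a non-equivariant specialization, in which $(-1)^{\ell(u)+\ell(v)+\ell(w)+d}\,d!\,\bar N_{u,v}^{w,d}$ is a nonnegative integer.

The $\hT$-fixed points of $\TG$ are the translations $t_\lambda$, for $\lambda$ in the coroot lattice. They are labelled so that $X_{s_0}$ joins $o=t_0$ to $t_{\theta^\vee}$. We use the same symbols for their classes. The Pontryagin product and the coproduct of $K^T_*(\Gr)$ are determined by $t_\lambda t_\mu=t_{\lambda+\mu}$ and $\Delta(t_\lambda)=t_\lambda\otimes t_\lambda$. Define
\begin{equation}\label{E:omega}
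\omega=-\sum_{\alpha\ \mathrm{long}}
\frac{(t_{\alpha^\vee}-1)\otimes(t_{\alpha^\vee}-1)}
{(1-e^{\alpha})(1-e^{-\alpha})\prod_{\langle\alpha^\vee,\beta\rangle<0}(1-e^{\beta})},
\end{equation}
where $\alpha$ and $\beta$ are roots of $G$. In simply laced types all roots count as long.

\begin{thm}\label{T:Pont}
The element $\omega$ belongs to $K^T_*(\Gr)\otimes_{R(T)}K^T_*(\Gr)$, and for every $w\in\Wgr$,
\[
\Delta(\cI_w)\exp(\sQ\,\omega)=\sum_{u,v,d}\bar N_{u,v}^{w,d}\,\sQ^d\,\cI_u\otimes\cI_v .
\]
\end{thm}

In types B and D this is an identity for the affine double $gq$- and $gd$-functions of \cite{BIS}; see Corollary \ref{C:BD}.

\subsection{Future problems}
We do not treat the other affine flag varieties. Our proof needs the flatness in Proposition \ref{P:flat}, which we establish only for the Grassmannian. It would also be desirable to have a version of Theorem \ref{T:Pont} that retains $q$.

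\subsection{Organization}
In \S\ref{S:maps} we study stable maps to $\TG$ and their jumping polynomials. In \S\ref{S:ring} we construct the ring and express each structure constant as one Euler characteristic. Positivity is proved in \S\ref{S:pos}, and Theorem \ref{T:Pont} in \S\ref{S:Pont}.

\section{Stable maps and jumping lines}\label{S:maps}

\subsection{Preliminaries}
We use the following known facts.

\begin{enumerate}
\item[(F1)] The Pl\"ucker coordinates, that is, the weight vectors in the restricted dual of the basic representation, generate a line bundle $\cO(1)$ on $\TG$ and separate points. The extremal coordinate $\pi_w$ vanishes on $X_w$ exactly along $\partial X_w$. See \cite{KS,Ku}.
\item[(F2)] Each $X^u$ has rational singularities. Locally it is the product of an infinite-dimensional affine space and an open subset of a Richardson variety, and Richardson varieties have rational singularities \cite{KuS}. See also \cite{BK}.
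\item[(F3)] Let $\Bun=G[\![z^{-1}]\!]\backslash\TG$ be the stack of $G$-bundles on $\PP^1$. The nontrivial bundles form a reduced Cartier divisor $\Theta$. Its preimage in $\TG$ is $X^{s_0}$, which has class $\cO(1)$. The determinant divisor of $R\Gamma(\PP^1,\ad\cE(-1))$ is $2h^\vee\Theta$. See \cite{KNR}.
\item[(F4)] If a local complete intersection variety $V$ has rational singularities, then its scheme of $m$-jets has dimension $(m+1)\dim V$ for every $m$ \cite{Mu}.
\end{enumerate}

Let $S$ be a reduced scheme of finite type with a map to $\TG$. Let $M_{n,d}(S)$ be the stack of pairs consisting of a point $s\in S$ and a genus zero stable map
\[
f\colon(C,p_0,\dots,p_n)\to\TG,\qquad \deg f^*\cO(1)=d,
\]
such that $f(p_0)$ is the image of $s$. We write $\ev_0$ for the projection to $S$, and $\ev_1,\dots,\ev_n$ for the evaluation maps to $\TG$. Let $\mathfrak M_{n+1}$ be the smooth stack of prestable genus zero curves with $n+1$ marked points.

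\subsection{Smoothness and the jumping polynomial}

\begin{prop}\label{P:smooth}
The stack $M_{n,d}(S)$ is algebraic, and it is smooth over $S\times\mathfrak M_{n+1}$ of relative dimension $2h^\vee d$.
\end{prop}

\begin{proof}
A map $f\colon C\to\TG$ is a $G$-bundle $\cE$ on $C\times\PP^1$, trivialized on the formal neighborhood of $C\times\infty$. Since $R\Gamma(C,\cO_C)=\C$, such a trivialization is determined by its restriction over $p_0$. That restriction can be prescribed freely whenever $\cE|_{C\times\infty}$ is trivial, and the same holds in families. Hence $M_{n,d}(S)$ is open in the algebraic stack of data
\[
\bigl(C,p_0,\dots,p_n,\ s,\ \cE,\ \cE|_{p_0\times\PP^1}\cong\cE_s\bigr).
\]

The relative deformation theory is governed by the cohomology of $\mathscr A=\ad\cE(-p_0\times\PP^1)$. Let $\mathrm{pr}\colon C\times\PP^1\to\PP^1$ be the projection. The restriction of $\mathscr A$ to $C\times\infty$ is acyclic. So $\mathrm{pr}_*\mathscr A=0$, and $\mathscr R=R^1\mathrm{pr}_*\mathscr A$ has finite support in $\Af^1$. It follows that $H^0(\mathscr A)=H^2(\mathscr A)=0$, and that $h^1(\mathscr A)$ is the length of $\mathscr R$.

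If $C=\PP^1$, this length is $-\chi(\ad\cE(-1,-1))$. Computing this Euler characteristic with the other projection and using (F3), we get $2h^\vee d$. In general $\mathscr A$ is filtered by the corresponding sheaves of the components of $C$, each pointed at its point nearest to $p_0$. The lengths add.
\end{proof}

For each component $C_j$ of $C$, the bundle $\cE$ defines a map $\Af^1\to\Bun$, $z\mapsto\cE|_{C_j\times z}$. Let $J_f(z)$ be the monic polynomial whose divisor is the sum of the pullbacks of $\Theta$ under these maps. We call it the \emph{jumping polynomial} of $f$.

By (F3) and the preceding proof, $J_f$ has degree $d$, and $J_f^{2h^\vee}$ is the monic equation of the determinant divisor of $R\,\mathrm{pr}_*\mathscr A$. The coefficients of that equation are regular functions of $f$. The coefficients of its monic root $J_f$ are polynomials in them. We thus obtain a morphism
\[
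J\colon M_{n,d}(S)\longrightarrow\Af^d
\]
to the space of monic polynomials of degree $d$.

Translating $f$ by an element of $G(\!(z^{-1})\!)$ does not change $\cE$ over $C\times\Af^1$, so it does not change $J_f$. Rotation by $c$ divides the roots of $J_f$ by $c$. Therefore $J$ is equivariant when $S\to\TG$ is, and
\begin{equation}\label{E:weights}
\text{the weights of $\hT$ on $\Af^d$ are }-\delta,-2\delta,\dots,-d\delta .
\end{equation}

\subsection{Properness}

\begin{prop}\label{P:proper}
There is a reduced closed subscheme $H\subset S\times\Af^d\times\TG$, projective over $S\times\Af^d$, which contains $(s,J_f,f(c))$ for all $(s,f)\in M_{n,d}(S)$ and all $c\in C$. It is $\hT$-stable if $S\to\TG$ is equivariant. The stack $M_{n,d}(S)$ is Deligne--Mumford and proper over $S\times\Af^d$, and its coarse space is projective over $S\times\Af^d$.
\end{prop}

\begin{proof}
Fix a faithful self-dual representation $V$ of $G$. A point $x\in\TG$ gives a $\C[z]$-lattice $L_x\subset V(\!(z^{-1})\!)$, consisting of the sections over $\Af^1$ of the vector bundle associated with $\cE_x$.

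Given $(s,f)$, let $\mathscr V$ be the vector bundle associated with $\cE$. The module $R^1\mathrm{pr}_*\mathscr V(-p_0\times\PP^1)$ is supported on the roots of $J_f$. By Riemann--Roch its length $m$ depends only on $V$ and $d$. So it is killed by $J_f^m$. Hence every element of $J_f^mL_s$ extends to a section of $\mathscr V$ over $C\times\Af^1$. In the trivialization at $\infty$ this section is constant along $C$, because $C$ is complete and connected. Thus $J_f^mL_s\subset L_{f(c)}$ for all $c$. Taking dual lattices gives
\[
J_f^{m}L_s\subset L_{f(c)}\subset J_f^{-m}L_s .
\]
In particular, the identification of $\cE_{f(c)}$ with $\cE_s$ at $\infty$ extends to the complement of the roots of $J_f$.

These inclusions define a closed subscheme of the Beilinson--Drinfeld Grassmannian of modifications of $\cE_s$ along the divisor of a monic polynomial. It is projective over $S\times\Af^d$ \cite[\S3.1]{Zhu}. Let $H$ be its reduction. The map $H\to S\times\Af^d\times\TG$ is a proper monomorphism, hence a closed immersion.

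The stack $M_{n,d}(S)$ is reduced by Proposition \ref{P:smooth}. The graph of $J$ therefore identifies it with a closed substack of the stack of stable maps to the fibers of $H\to S\times\Af^d$. The latter is a proper Deligne--Mumford stack over $S\times\Af^d$ with projective coarse space \cite{FP}.
\end{proof}

\subsection{Flatness}
On based maps, $J$ is a factorization morphism in the sense of \cite{BFG}. We give a direct proof of the flatness that we need.

\begin{prop}\label{P:flat}
The morphism $(\ev_0,J)\colon M_{n,d}(S)\to S\times\Af^d$ is flat.
\end{prop}

\begin{proof}
By the fiberwise criterion we may take $S$ to be a point. By translation we may take this point to be $o$. The source is then smooth, so it suffices to show that every fiber of $J$ has codimension at least $d$. Loop rotation contracts $\Af^d$ to the polynomial $z^d$. By properness and semicontinuity, it suffices to treat the fiber over $z^d$.

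By Proposition \ref{P:smooth} we may fix the curve $C$. A map from $C$ is built one component at a time, starting from $p_0$, and $J_f$ is the product of the jumping polynomials of the components. So we may assume that $C=\PP^1$.

Restrict $\cE$ to $C\times\operatorname{Spec}\C[z]/(z^d)$. This defines a morphism from the space of based maps to the stack of $(d-1)$-jets of $\Bun$. Its differential is the composite of the surjections
\[
H^1(C\times\PP^1,\mathscr A)=H^0(\mathscr R)\longrightarrow H^0(\mathscr R/z^d\mathscr R)
\longrightarrow H^1\bigl(C\times\operatorname{Spec}\C[z]/(z^d),\ad\cE\bigr).
\]
Hence the morphism is smooth. The locus $J_f=z^d$ is the preimage of the $(d-1)$-jets of $\Theta$. By (F2) and (F3), $\Theta$ is a hypersurface with rational singularities. Applying (F4) in smooth charts of $\Bun$, we see that these jets have codimension $d$.
\end{proof}

\section{The quantum $K$-ring}\label{S:ring}

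\subsection{Gromov--Witten invariants}
Let $S$ be a projective $\hT$-variety with an equivariant map to $\TG$, and let $M=M_{n,d}(S)$. Let $\cF$ be an equivariant class on $M$. Its pushforward under $J$ is a coherent class on $\Af^d$, and by \eqref{E:weights} this class has a character $\chi(M,\cF)\in R'$. Let $M_0$ be the scheme-theoretic fiber of $J$ over $z^d$, which is proper. Proposition \ref{P:flat} and the Koszul resolution give
\begin{equation}\label{E:Koszul}
\chi(M_0,\cF|_{M_0})=\prod_{k=1}^d(1-q^{-k})\cdot\chi(M,\cF).
\end{equation}
Here and below, pullbacks of classes are derived.

Each evaluation map $\ev_i$ meets only finitely many $X^u$. So $\ev_i^*a$ is the class of a perfect complex for every $a\in K^*$. For a coherent class $\xi$ on a Schubert variety $S\subset\Gr$, put
\[
\langle A_{n,d}(a_1,\dots,a_n),\xi\rangle=\chi\bigl(M_{n,d}(S),\ \ev_0^*\xi\cdot\ev_1^*a_1\cdots\ev_n^*a_n\bigr).
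\]
Since $\ev_0$ is flat, this depends only on the image of $\xi$ in $K_*$. By \eqref{E:Koszul} it defines an element $A_{n,d}(a_1,\dots,a_n)$ of $(q;q)_d^{-1}K^*$. Extend these operations linearly, and set
\[
A=\sum_{d\ge0}Q^dA_{2,d},\qquad \Psi=\mathrm{id}+\sum_{d\ge1}Q^dA_{1,d},\qquad a\star b=\Psi^{-1}A(a,b).
\]
The pairing $\langle\Psi a,\xi\rangle$ is the quantum metric, so this is the product of \cite{Gi2,Lee}. Modulo $Q$ it is the tensor product.

\subsection{Gluing}

\begin{lem}\label{L:glue}
Let $H$ be a reduced $\hT$-scheme with finitely many fixed points, which is projective over a product of spaces $\Af^{d'}$ with weights as in \eqref{E:weights}. Let $h\colon H\to\TG$ be equivariant. For every equivariant coherent class $\cF$ on $H$,
\[
\chi\bigl(M_{n,d}(H),\ \ev_0^*\cF\cdot\ev_1^*a_1\cdots\ev_n^*a_n\bigr)=\chi\bigl(H,\ \cF\cdot h^*A_{n,d}(a_1,\dots,a_n)\bigr).
\]
\end{lem}

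\begin{proof}
Both sides are $R$-linear in $\cF$. By the localization theorem \cite{Th}, the classes of the fixed points span the equivariant Grothendieck group of $H$ over the fraction field of $R$. For the class of a fixed point, the equality is the definition of $A_{n,d}$.
\end{proof}

Consider a chain of stable maps in which the point $p_0$ of each piece is glued to a marked point of the preceding piece, and the first piece starts on a Schubert variety. Apply Proposition \ref{P:proper} repeatedly. It shows that, on the stack of such chains, evaluation at any marked point factors through a proper map to a scheme $H$ as in Lemma \ref{L:glue}. By flat base change and the lemma, we may remove the last piece of a chain and insert the corresponding $A_{n,d}$ at its node. Thus Euler characteristics on stacks of chains are computed by composing the operations $A_{n,d}$.

\subsection{Associativity and the structure constants}
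Choose a reduced word for $w\in\Wgr$. Let $\widetilde X_w\to X_w$ be the Bott--Samelson resolution, and let $\partial\widetilde X_w$ be the complement of the open cell. This is a normal crossing divisor. The class of $\cO(-\partial\widetilde X_w)$ pushes forward to $\cI_w$. Indeed, inclusion--exclusion expresses the pushforward as $(D_{i_1}-1)\cdots(D_{i_\ell}-1)[o]$, where the $D_i$ are the Demazure operators. This is the standard formula for $\cI_w$ \cite{LSS}.

Put $Y=M_{2,d}(\widetilde X_w)$. Let $D\subset Y$ be the divisor of curves having a node that separates $p_0$ from $\{p_1,p_2\}$, and put
\[
\partial Y=D+\ev_0^{-1}(\partial\widetilde X_w).
\]
By Proposition \ref{P:smooth}, $Y$ is smooth of dimension $\ell(w)+2h^\vee d$, and $\partial Y$ has normal crossings.

\begin{thm}\label{T:ring}
The product $\star$ is commutative and associative, with unit $1$. Moreover,
\begin{equation}\label{E:N}
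N_{u,v}^{w,d}=\chi\bigl(Y,\ \ev_1^*\cO^u\cdot\ev_2^*\cO^v\cdot\cO(-\partial Y)\bigr).
\end{equation}
\end{thm}

\begin{proof}
We follow \cite{Gi2,BM}. Commutativity is clear. For $d>0$, forgetting $p_2$ exhibits $M_{2,d}(S)$ as the universal curve over $M_{1,d}(S)$. Hence $A(a,1)=\Psi a$, and $1$ is a unit.

Divide the marked points into two nonempty sets. The nodes of a prestable curve that separate the two sets are linearly ordered. Let $\mathfrak D\subset\mathfrak M_{n+1}$ be the normal crossing divisor of curves with such a node. Let $\mathfrak D^{(k)}$ be the stack of curves with $k$ such nodes chosen. There is an exact sequence
\begin{equation}\label{E:incl}
0\to\cO(-\mathfrak D)\to\cO\to\cO_{\mathfrak D^{(1)}}\to\cO_{\mathfrak D^{(2)}}\to\cdots .
\end{equation}
Its pullback to $M_{n,d}(S)$ is finite, and it is exact by Proposition \ref{P:smooth}. The pullback of $\mathfrak D^{(k)}$ is the stack of chains of $k+1$ stable maps of total degree $d$.

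First take the partition $\{p_0\}\sqcup\{p_1,p_2\}$, and sum over all degrees with weight $Q^d$. By gluing, $\mathfrak D^{(k)}$ contributes $(\Psi-\mathrm{id})^kA(a,b)$. So $\cO(-\mathfrak D)$ contributes $\Psi^{-1}A(a,b)$. Pairing with $\cI_w$ and using flat base change along $\widetilde X_w\to X_w$ gives \eqref{E:N}.

Next take $\{p_0,p_3\}\sqcup\{p_1,p_2\}$, with insertions $a,b,c$ at $p_1,p_2,p_3$. By \eqref{E:incl}, $\cO_{\mathfrak D}$ contributes
\[
\sum_{k\ge1}(-1)^{k-1}A\bigl((\Psi-\mathrm{id})^{k-1}A(a,b),c\bigr)=\Psi\bigl((a\star b)\star c\bigr).
\]
Here $\mathfrak D$ is a scheme-theoretic fiber of $\mathfrak M_4\to\overline M_{0,4}=\PP^1$, and $\hT$ acts trivially on this $\PP^1$. So the class of $\cO_{\mathfrak D}$ is unchanged by permutations of $p_1,p_2,p_3$. Therefore $(a\star b)\star c$ is symmetric in $a,b,c$, which proves associativity.
\end{proof}

\section{Positivity}\label{S:pos}

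Fix $u,v,w$ and $d$, and keep the notation $Y$ and $\partial Y$. Let $Y_0=J^{-1}(z^d)$. We regard $\Af^d$ as the representation \eqref{E:weights}, whose determinant has class $q^{d(d+1)/2}$. By \eqref{E:Koszul} and \eqref{E:N},
\begin{equation}\label{E:P}
P:=(-1)^d(q;q)_d\,N_{u,v}^{w,d}
=\chi\bigl(Y_0,\ \ev_1^*\cO^u\cdot\ev_2^*\cO^v\cdot\cO(-\partial Y)\otimes\det\Af^d\bigr)\in R .
\end{equation}

\subsection{Mixing spaces}
Expand $P$ as a formal power series
\[
P=\sum_{\bj}c_{\bj}\prod_{i=0}^r(1-e^{\alpha_i})^{j_i},\qquad c_{\bj}\in\Z,
\]
and fix $\bj=(j_0,\dots,j_r)$. As in \cite{AGM}, let $E=\prod_i(\C^{j_i+1}\setminus0)$, where $\hT$ acts on the $i$-th factor by $\alpha_i$. Put
\[
\PP=E/\hT=\prod_i\PP^{j_i},\qquad Y_\PP=(E\times Y)/\hT,\qquad \cN=(E\times\Af^d)/\hT,
\]
and define $(Y_0)_\PP$ and $(\partial Y)_\PP$ in the same way. The representation of weight $\sum n_i\alpha_i$ gives the line bundle $\cO(n_0,\dots,n_r)$ on $\PP$. So $1-e^{\alpha_i}$ becomes the class of a hyperplane in the $i$-th factor. By \eqref{E:weights},
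\begin{equation}\label{E:gg}
\cN^*\text{ is a direct sum of globally generated line bundles.}
\end{equation}

The map $J$ gives a section of the pullback of $\cN$ to $Y_\PP$, with zero scheme $(Y_0)_\PP$. By \eqref{E:gg}, $\cN$ is a subbundle of $\PP\times\mathbb V$, where $\mathbb V=H^0(\PP,\cN^*)^*$. By Proposition \ref{P:proper} we obtain a proper morphism
\[
\rho\colon Y_\PP\to\mathbb V,
\]
projective on the coarse space. As a set, $\rho^{-1}(0)=(Y_0)_\PP$.

Let $\partial\PP$ be the union of the pullbacks of one hyperplane from each factor of positive dimension. Let $\partial\subset Y_\PP$ be the sum of $(\partial Y)_\PP$ and the preimage of $\partial\PP$. It is a normal crossing divisor. Since $\chi(\PP^k,\cO(-1))=\delta_{k0}$, formula \eqref{E:P} gives the non-equivariant formula
\begin{equation}\label{E:cj}
c_{\bj}=\chi\bigl((Y_0)_\PP,\ \ev_1^*\cO^u\cdot\ev_2^*\cO^v\cdot\cO(-\partial)\otimes\det\cN\bigr).
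\end{equation}

\subsection{The boundary divisor}
Let $Y^\circ\subset Y$ be the dense open set where $C$ is irreducible and $f(p_0)$ lies in the open cell of $X_w$.

\begin{lem}\label{L:ample}
There is an effective Cartier divisor $B$ on $Y_\PP$ with support $\partial$, such that $\cO(B)$ is the pullback of a very ample line bundle under a morphism that is injective on $(Y^\circ)_\PP$.
\end{lem}

\begin{proof}
Let $H$ be as in Proposition \ref{P:proper}. It is noetherian. So by (F1), finitely many Pl\"ucker coordinates generate $\cO(1)$ on $H$ and separate the points of its image in $\TG$. We include $\pi_w$ among them. They turn each point of $Y$ into a stable map of degree $d$ to a projective space $\PP^N$.

Stabilize $(C,p_0,p_1,p_2)$ to $(\PP^1,0,1,\infty)$. Givental's morphism from the graph space \cite{Gi1} then gives an equivariant morphism $\varphi$ from $Y$ to the projective space of $(N+1)$-tuples of binary forms of degree $d$. The tuple $\varphi(f)$ represents the restriction of $f$ to the distinguished component $\PP^1$ of $C$. Its common zeros are the points where trees of positive degree are attached, with multiplicities equal to those degrees. In particular $\varphi$ is injective on $Y^\circ$.

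Let $\sigma$ be the value at $0$ of the binary form belonging to $\pi_w$. It is a $\hT$-eigensection of $\varphi^*\cO(1)$. A tree attached at $0$ carries only the marked point $p_0$, so it has positive degree by stability. Thus $\sigma$ vanishes on $D$. Outside $D$, it vanishes exactly where $\pi_w(f(p_0))=0$. By (F1), the zero set of $\sigma$ is $\partial Y$.

The map $\varphi$ induces a map from $Y_\PP$ to a projective bundle over $\PP$. Take
\[
B=(\operatorname{div}\sigma)_\PP+m\,\partial\PP,\qquad m\gg0 . \qedhere
\]
\end{proof}

\subsection{Transversality}
Let $U^\pm\subset I^\pm$ be the preimages of the unipotent radicals of the opposite Borel subgroups of $G$. The quotient $\cB=U^-\backslash\TG$ parametrizes $G$-bundles on $\PP^1$ with a unipotent reduction at $\infty$. It is a smooth algebraic stack, locally of finite type.

The class $\cO^u$ is pulled back from the closed substack $\cB^u=U^-\backslash X^u$. Let $\widetilde\cB^u\to\cB^u$ be the resolution that is functorial for smooth morphisms \cite[Theorem 3.36]{Ko}. It is $\hT$-equivariant, and it is projective over quasi-compact open substacks. By (F2), the derived pushforward of its structure sheaf is $\cO_{\cB^u}$.

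\begin{lem}\label{L:trans}
There are an affine open neighborhood $\mathbb V'$ of $0$ in $\mathbb V$, a smooth Deligne--Mumford stack $Z$, possibly empty, and a projective morphism $Z\to\rho^{-1}(\mathbb V')$ with the following properties.
\begin{enumerate}
\item $Z$ has pure dimension $|\bj|+\ell(w)+2h^\vee d-\ell(u)-\ell(v)$.
\item The pullback $\partial Z$ of $\partial$ is a reduced normal crossing divisor.
\item A dense open subset of $Z$ maps injectively into $(Y^\circ)_\PP$.
\item The preimage $Z_0$ of $(Y_0)_\PP$ has pure codimension $d$ in $Z$.
\item $c_{\bj}=\chi\bigl(Z_0,\cO(-\partial Z)\otimes\det\cN\bigr)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\beta$ be a positive real root, with root subgroup $x_\beta$. Let $s$ be a polynomial function on $E$ with $s(te)=\beta(t)s(e)$ for $t\in\hT$. Such functions have no common zero. The map $x_\beta(s)\colon E\to U^+$ is equivariant for conjugation by $\hT$. Consider the one-parameter groups of equivariant maps
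\[
c\mapsto x_\beta(cs),\qquad c\mapsto x_\alpha(s')\,x_{k\delta-\alpha}(cs)\,x_\alpha(s')^{-1},
\]
where $\alpha$ is a positive root of $G$ and $k\ge1$. At each point of $E$, the derivatives of the first kind span the positive real root spaces. Those of the second kind then supply the positive imaginary root spaces. Together they span $\operatorname{Lie}U^+$.

We have $\mathfrak g(\!(z^{-1})\!)=\operatorname{Lie}U^+\oplus\operatorname{Lie}I^-$, and the groups $I^-$ and $U^-$ have the same orbits on $\TG$. So at every point of $\TG$, the algebra $\operatorname{Lie}U^+$ surjects onto the tangent space of $\cB$. Let the above one-parameter groups act separately on the two factors of $\TG\times\TG$. Since $E\times Y$ is noetherian, a product of finitely many of them gives an affine space $\Gamma$ and an equivariant morphism
\[
\Phi\colon\Gamma\times E\times Y\to\cB\times\cB,\qquad
(\gamma,e,y)\mapsto\gamma(e)\cdot(\ev_1(y),\ev_2(y)),
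\]
whose derivative in the $\Gamma$-direction is surjective wherever $\gamma=0$.

Let $\mathscr W$ be the open set where this derivative is surjective. The stack $(Y_0)_\PP$ is proper. So, after replacing $\Gamma$ by a neighborhood of $0$, we may assume that $\mathscr W$ contains $\Gamma\times E\times Y_0$. The morphism $\mathscr W\to E\times Y\times\cB\times\cB$ is smooth. Put
\[
\cZ=\bigl(\mathscr W\times_{\cB\times\cB}(\widetilde\cB^u\times\widetilde\cB^v)\bigr)/\hT .
\]
Then $\cZ$ is smooth over $Y_\PP$. It is therefore smooth, the pullback of $\partial$ has normal crossings, and the preimage $\cZ_0$ of $(Y_0)_\PP$ has codimension $d$ by Proposition \ref{P:flat}. The points that lie over $(Y^\circ)_\PP$ and at which both resolutions are isomorphisms form a dense open subset of $\cZ$. By generic smoothness and generic flatness, the fiber $\cZ_\gamma$ over a general $\gamma\in\Gamma$ satisfies (1)--(4).

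The open set $\mathscr W_\gamma/\hT$ contains $\rho^{-1}(0)$, and $\rho$ is proper. So this set contains $\rho^{-1}(\mathbb V')$ for some affine neighborhood $\mathbb V'$ of $0$. Let $Z$ be the part of $\cZ_\gamma$ over $\mathbb V'$.

It remains to prove (5). By flat base change, the derived pushforward of $\cO_{\cZ_0}$ to $\Gamma\times(Y_0)_\PP$ is the perfect complex induced by $\Phi^*\cO_{\cB^u\times\cB^v}$. Tensor it with $\cO(-\partial)\otimes\det\cN$ and push it forward to $\Gamma$. The result is a perfect complex, so the Euler characteristics of its fibers are constant. At $0$ we get \eqref{E:cj}. At a general point, where $\cZ_0$ is flat over $\Gamma$, we get the right side of (5).
\end{proof}

\subsection{The vanishing theorem}
We use the relative Kawamata--Viehweg theorem in the following form \cite[Theorem 1-2-5 and Remark 1-2-6]{KMM}. Let $(V,\Delta_V)$ be a klt pair, projective over an affine variety, and let $F$ be a $\mathbb Q$-Cartier Weil divisor on $V$. If $F-K_V-\Delta_V$ is relatively nef and big, then $H^i(V,\cO(F))=0$ for all $i>0$.

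\begin{prop}\label{P:van}
We have $H^i\bigl(Z_0,\cO_Z(K_Z+\partial Z)|_{Z_0}\bigr)=0$ for all $i>0$.
\end{prop}

\begin{proof}
Let $\bar Z$ be the coarse space of $Z$. Let $\bar\partial$ be the reduced image of $\partial Z$, and let $\bar B$ be the $\mathbb Q$-divisor on $\bar Z$ induced by $B$. The variety $\bar Z$ has quotient singularities and is projective over $\mathbb V'$. The pair $(\bar Z,\bar\partial)$ is log canonical, and it is klt outside $\bar\partial$. Since $\bar B$ has support $\bar\partial$, the pair $(\bar Z,\bar\partial-\epsilon\bar B)$ is klt for small rational $\epsilon>0$. By Lemmas \ref{L:ample} and \ref{L:trans}(3), $\bar B$ is relatively nef and big on every component.

The generic stabilizers of $Z$ are trivial, so the pushforward of $\cO_Z(K_Z+\partial Z)$ to $\bar Z$ is $\cO(K_{\bar Z}+\bar\partial)$. The Kawamata--Viehweg theorem now gives
\[
H^i\bigl(Z,\cO_Z(K_Z+\partial Z)\otimes\mathscr L\bigr)=0\qquad(i>0)
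\]
for every globally generated line bundle $\mathscr L$ on $\PP$. By \eqref{E:gg}, the same vanishing holds with $\bigwedge^k\cN^*$ in place of $\mathscr L$.

By Lemma \ref{L:trans}(4), the Koszul complex
\[
0\to\textstyle\bigwedge^d\cN^*\to\cdots\to\cN^*\to\cO_Z\to\cO_{Z_0}\to0
\]
is exact. Tensor it with $\cO_Z(K_Z+\partial Z)$. We obtain a finite left resolution of $\cO_Z(K_Z+\partial Z)|_{Z_0}$ by sheaves without higher cohomology, and the proposition follows.
\end{proof}

\begin{thm}\label{T:pos}
The positivity statement \eqref{E:main} holds.
\end{thm}

\begin{proof}
The stack $Z_0$ is a proper local complete intersection. Its dualizing sheaf is the restriction of $\cO_Z(K_Z)\otimes\det\cN$. Lemma \ref{L:trans}(5), Serre duality \cite{Ni} and Proposition \ref{P:van} give
\[
c_{\bj}=(-1)^{\dim Z_0}\,h^0\bigl(Z_0,\cO_Z(K_Z+\partial Z)|_{Z_0}\bigr).
\]
Here $\dim Z_0\equiv|\bj|+\ell(u)+\ell(v)+\ell(w)+d \pmod 2$, unless $Z_0$ is empty and $c_{\bj}=0$. By \eqref{E:P},
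\[
(-1)^{\ell(u)+\ell(v)+\ell(w)}(q;q)_d\,N_{u,v}^{w,d}=\sum_{\bj}|c_{\bj}|\prod_i(e^{\alpha_i}-1)^{j_i}.
\]

To see that the sum is finite, substitute $1+x$ for every $e^{\alpha_i}$. The left side becomes a Laurent polynomial in $1+x$. If it had a pole at $x=-1$, its Taylor coefficients at $x=0$ would eventually alternate in sign. They are nonnegative, so it is a polynomial in $x$. Hence $c_{\bj}=0$ when $|\bj|$ is large.
\end{proof}

\section{The quantum product and the Pontryagin product}\label{S:Pont}

\subsection{Lines through the base point}
A \emph{line} is a rational curve of degree one. The $G$-orbit of the line $X_{s_0}$ is the flag variety $G/P_\theta$ of long root elements, which has dimension $2h^\vee-3$.

\begin{lem}\label{L:lines}
Every line in $\Gr$ through $o$ is a $G$-translate of $X_{s_0}$.
\end{lem}

\begin{proof}
These lines are the points of the fiber of $J\colon M_{0,1}(o)\to\Af^1$ over the polynomial $z$. By \S\ref{S:maps}, this fiber is projective of pure dimension $2h^\vee-3$. The group $G[z]$ acts on it through a quotient $G(\C[z]/(z^k))$, which is connected. So each irreducible component is $G$-stable and, by the Borel fixed point theorem, contains an $I^+$-stable line. The only such line is $X_{s_0}$. Each component therefore contains $G/P_\theta$, and the dimensions agree.
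\end{proof}

Let $\Lambda$ be the variety of triples $(L,x,y)$, where $L\subset\Gr$ is a line through $o$ and $x,y\in L$. It is a $\PP^1\times\PP^1$-bundle over $G/P_\theta$. Let $[\Lambda]\in K^T_*(\Gr)^{\otimes2}$ be the pushforward of its structure sheaf under $(x,y)$. Let $\vartheta\in K^T_*(\Gr)$ be the pushforward under $x$. Then $\Delta(\vartheta)$ is the class of the diagonal $\{x=y\}\subset\Lambda$.

\begin{lem}\label{L:omega}
We have $\omega=[\Lambda]-\Delta(\vartheta)$.
\end{lem}

\begin{proof}
The $T$-fixed lines through $o$ are the lines $L_\alpha$ joining $o$ to $t_{\alpha^\vee}$, for $\alpha$ long. The tangent weights of $L_\alpha$ at these two points are $\alpha$ and $-\alpha$. In our convention a tangent weight $\beta$ contributes $(1-e^\beta)^{-1}$ to the localization formula. Hence
\[
[\cO_{L_\alpha}]=\frac1{1-e^\alpha}+\frac{t_{\alpha^\vee}}{1-e^{-\alpha}},\qquad
[\cO_{L_\alpha}]^{\otimes2}-\Delta[\cO_{L_\alpha}]
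=-\frac{(t_{\alpha^\vee}-1)\otimes(t_{\alpha^\vee}-1)}{(1-e^\alpha)(1-e^{-\alpha})}.
\]
The tangent weights of $G/P_\theta$ at $L_\alpha$ are the roots $\beta$ with $\langle\alpha^\vee,\beta\rangle<0$. Summing over $\alpha$ gives \eqref{E:omega}.
\end{proof}

\subsection{Separating the jumping lines}
We denote specialization at $q=1$ by a bar.

\begin{prop}\label{P:fusion}
For $a,b\in K^*$ and $\xi\in K_*$,
\[
\lim_{q\to1}(q-1)^d\langle A_{2,d}(a,b),\xi\rangle=\frac1{d!}\,\bigl\langle\bar a\otimes\bar b,\ \Delta(\bar\xi)\,[\Lambda]^d\bigr\rangle .
\]
\end{prop}

\begin{proof}
By \eqref{E:Koszul}, the left side is $R(T)$-linear in $\bar\xi$. So we may assume that $\xi=t_\lambda$, and that $a$ and $b$ are Schubert classes. Put $M=M_{2,d}(t_\lambda)$. The left side is then $1/d!$ times the $T$-equivariant Euler characteristic of $\ev_1^*a\cdot\ev_2^*b$ on $M_0$.

The map $J$ is proper and flat, and $T$ acts trivially on $\Af^d$. We may therefore replace $M_0$ by the fiber $M'$ over a general polynomial $\prod_{j=1}^d(z-z_j)$. This fiber is smooth, and the maps with irreducible domain are dense in it.

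Translate by the loop in the torus that carries $t_\lambda$ to $o$. By the proof of Proposition \ref{P:proper}, the curves of $M'$ then lie in the space of modifications of the trivial bundle at $z_1,\dots,z_d$. This space is a product $\prod_j\Gr_{z_j}$ of copies of $\Gr$, and the degree of a curve is the sum of the degrees of its projections. No projection is constant, because $\cE|_{C\times z_j}$ is nontrivial. So every projection has degree one. Conversely, a curve of multidegree $(1,\dots,1)$ has jumping polynomial $\prod_j(z-z_j)$.

If $C$ is irreducible, each projection maps it isomorphically onto a line through $o$. This isomorphism is determined by the images of $p_1$ and $p_2$. By Lemma \ref{L:lines}, $M'$ is thus $T$-equivariantly birational to $\Lambda^d$, compatibly with the two maps to $\TG$. Both $\Lambda^d$ and the coarse space of $M'$ have rational singularities. Passing to a common equivariant resolution, we may compute the Euler characteristic on $\Lambda^d$.

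The variety $\Lambda^d$ has finitely many $T$-fixed points. The image in $\TG$ of a fixed point $(t_{\mu_1},\dots,t_{\mu_d})\in\prod_j\Gr_{z_j}$, translated back, differs from $t_{\lambda+\mu_1+\dots+\mu_d}$ by a product of the torus-valued loops $(1-z_j/z)^{\pm\mu_j}$. These loops lie in $I^-$ and commute with $T$. So a Schubert class has the same $T$-equivariant restriction to the two points. The localization formula on $\Lambda^d$ therefore gives $\langle\bar a\otimes\bar b,(t_\lambda\otimes t_\lambda)[\Lambda]^d\rangle$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Pont}]
The first assertion follows from Lemma \ref{L:omega}. Substitute $Q=(q-1)\sQ$ and put $q=1$. Proposition \ref{P:fusion} and the identity $\Psi a=A(a,1)$ give
\[
\langle\bar A(a,b),\xi\rangle=\bigl\langle a\otimes b,\ \Delta(\xi)\exp(\sQ[\Lambda])\bigr\rangle,\qquad
\langle\bar\Psi a,\xi\rangle=\bigl\langle a,\ \xi\exp(\sQ\vartheta)\bigr\rangle .
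\]
The coproduct $\Delta$ is a ring homomorphism. Hence
\[
\langle a\star b,\xi\rangle
=\bigl\langle\bar A(a,b),\ \xi\exp(-\sQ\vartheta)\bigr\rangle
=\bigl\langle a\otimes b,\ \Delta(\xi)\exp(\sQ\,\omega)\bigr\rangle .
\]
Now take $a=\cO^u$, $b=\cO^v$ and $\xi=\cI_w$.
\end{proof}

\begin{example}
Let $G=SL_2$, with positive root $\alpha$, and write $k_n$ for the class $\cI_w$ with $\ell(w)=n$. Then
\[
k_1=\frac{t_{\alpha^\vee}-1}{1-e^{-\alpha}},\qquad
k_1+(1-e^\alpha)k_2=\frac{t_{-\alpha^\vee}-1}{1-e^{\alpha}},
\]
and \eqref{E:omega} becomes
\[
\omega=e^\alpha(k_1\otimes k_2+k_2\otimes k_1)-k_1\otimes k_1+e^\alpha(1-e^\alpha)\,k_2\otimes k_2 .
\]
Index the Schubert classes by length. The nonzero non-equivariant constants of degree one with $\ell(w)=0$ are $\bar N_{1,2}^{0,1}=\bar N_{2,1}^{0,1}=1$ and $\bar N_{1,1}^{0,1}=-1$. Their signs agree with the Main Theorem.
\end{example}

\subsection{Types B and D}
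Let $G$ have type $\mathrm B_n$ or $\mathrm D_n$. Its long roots are $\pm a_i\pm a_j$, with coroots $\pm\varepsilon_i\pm\varepsilon_j$. Following \cite{BIS}, put $b_i=1-e^{-a_i}$ and $\bar b_i=1-e^{a_i}$. For $\lambda=\sum_i m_i\varepsilon_i$, put
\[
\eta_\lambda(y)=\prod_{i=1}^n\prod_{k\ge1}\Bigl(\frac{1-\bar b_iy_k}{1-b_iy_k}\Bigr)^{m_i}.
\]
By the Main Theorem of \cite{BIS}, the assignment $t_\lambda\mapsto\eta_\lambda(y)$ embeds $K^T_*(\Gr)$ in a completed ring of symmetric functions. It sends $\cI_w$ to the function $gx_w^{(n)}(y|b)$, which is $gq_w^{(n)}(y|b)$ in type B and $gd_w^{(n)}(y|b)$ in type D. Let $y'$ be a second alphabet. Define $\omega(y,y')$ by replacing the numerators in \eqref{E:omega} with $(\eta_{\alpha^\vee}(y)-1)(\eta_{\alpha^\vee}(y')-1)$.

\begin{cor}\label{C:BD}
In types $\mathrm B_n$ and $\mathrm D_n$, the constants $\bar N_{u,v}^{w,d}$ are determined by
\[
gx^{(n)}_w(y\sqcup y'|b)\,\exp\bigl(\sQ\,\omega(y,y')\bigr)
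=\sum_{u,v,d}\bar N_{u,v}^{w,d}\,\sQ^d\,gx^{(n)}_u(y|b)\,gx^{(n)}_v(y'|b).
\]
\end{cor}

\begin{proof}
We have $\eta_\lambda(y\sqcup y')=\eta_\lambda(y)\eta_\lambda(y')$, so $\Delta$ corresponds to the union of alphabets. Apply Theorem \ref{T:Pont}.
\end{proof}

\end{document}
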